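\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathcal E}
\newcommand{\W}{\mathcal W}
\newcommand{\B}{\mathcal B}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Inverse problem for anisotropic elastic waves]{Inverse problem for the
elastic wave equation with fully anisotropic stiffness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the recovery of a smooth elastic medium in three dimensions, that is,
of the density and all 21 components of the stiffness tensor, from waves
generated and recorded in an open set. We prove uniqueness in every region that
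can be swept, starting from this set, by surfaces on which two pointwise
algebraic conditions hold. These conditions are satisfied by an open and dense
set of tensors and normal directions. In particular, a medium whose stiffness is,
up to a variable scalar factor, uniformly close to a generic constant tensor is
determined by its Dirichlet-to-Neumann operator and its Taylor series at the
boundary. No material symmetry, analyticity, convexity or non-trapping is
assumed, and the competing medium is arbitrary.
\end{abstract}
\maketitle

\section{Introduction}

A \emph{stiffness tensor} is a real tensor $c=(c_{ijkl})_{i,j,k,l=1}^3$ with
$c_{ijkl}=c_{jikl}=c_{klij}$ that is positive definite on symmetric matrices.
A \emph{medium} $(\rho,c)$ consists of a positive function and a field of
stiffness tensors on $\R^3$, both smooth and constant outside a compact set.
A force $f\in C_0^\infty((0,\infty)\times\R^3;\R^3)$ produces the displacement
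$u=u^f$ that solves
\begin{equation}\label{wave}
\rho\,\p_t^2u_i-\sum_{j,k,l}\p_j(c_{ijkl}\p_lu_k)=f_i,
\qquad u|_{t=0}=\p_tu|_{t=0}=0.
\end{equation}
Measurements in an open set $\omega\subset\R^3$ are described by the operator
\[
\Lambda_{\rho,c,\omega}:f\mapsto u^f|_{(0,\infty)\times\omega},
\qquad f\in C_0^\infty((0,\infty)\times\omega;\R^3).
\]
We ask whether it determines $\rho$ and $c$ outside $\omega$.

This is the basic uniqueness question of seismic and ultrasonic imaging in
anisotropic solids. Its scalar counterpart is solved by the boundary control
method, which rests on the fact that waves from $\omega$ can be controlled in
exactly the region that they reach. The system \eqref{wave} has three speeds in
a typical direction, and the two regions differ. To our knowledge, no uniqueness
theorem has been available for general smooth stiffness tensors.

Our hypotheses concern the Christoffel matrix and its characteristic polynomial,
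\[
a_{ik}(\xi)=\rho^{-1}\sum_{j,l}c_{ijkl}\xi_j\xi_l,\qquad
P(\tau,\xi)=\det(a(\xi)-\tau^2I).
\]
The \emph{slowness surface} is the complex projective surface $P=0$.
We call $c$ \emph{regular} if
\begin{itemize}
\item[(R1)] the slowness surface has finitely many singular points, and
\item[(R2)] the restriction of $P$ to each real hyperplane of $\R^4$ has no
repeated factor.
\end{itemize}
A covector $\nu\in\R^3\setminus0$ is \emph{simple} for $c$ if, for each real
$\theta$ not parallel to $\nu$, the polynomial $s\mapsto\det a(\theta+s\nu)$ has
six distinct roots. These roots are the Stroh eigenvalues. Neither notion
depends on $\rho$, or changes when $c$ is multiplied by a positive number.
All tensors outside a proper algebraic set are regular, and for a regular tensor
all covectors outside finitely many planes are simple, see
Lemmas \ref{generic} and \ref{dimension}.

\begin{theorem}\label{main}
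Let $(\rho_1,c_1)$ and $(\rho_2,c_2)$ be media with
$\Lambda_{\rho_1,c_1,\omega}=\Lambda_{\rho_2,c_2,\omega}$.
Let $\psi$ be a smooth real function on an open set $O\subset\R^3$ such that
\[
E=\{x\in O\setminus\omega;\ \psi(x)\le0\}
\]
is compact. Suppose that for every $x\in E$ the tensor $c_1(x)$ is regular and
$d\psi(x)$ is simple for it. Then $\rho_1=\rho_2$ and $c_1=c_2$ on $\omega\cup E$.
\end{theorem}

The level surfaces of $\psi$ may bend either way. For example, $\omega$ may be a
thin neighbourhood of a flat patch and $E$ a lens beneath it. For a bounded body,
the Dirichlet-to-Neumann operator sends the boundary displacement of a wave that
starts from rest to its boundary traction, for $0<t<\infty$.

\begin{corollary}\label{cor}
Let $M\subset\R^3$ be a bounded smooth domain. Suppose that two smooth media on
$\overline M$ agree to infinite order on $\p M$ and have the same
Dirichlet-to-Neumann operator. If $c_1$ is regular on $\overline M$ and some
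$\psi\in C^\infty(\overline M)$ has $d\psi$ everywhere simple for $c_1$, then the
media coincide.

For each $c_0$ in an open dense set of stiffness tensors there is $\e_0>0$ such
that this hypothesis holds whenever $|\gamma c_1-c_0|<\e_0$ on $\overline M$ for
some positive function $\gamma$.
\end{corollary}

There is no restriction on the density or on the derivatives of the stiffness,
so caustics and trapped rays are allowed. Two cases are not covered. Isotropic
and transversely isotropic tensors are not regular. Also, we cannot cross a
surface whose normal is not simple. Simplicity is the hypothesis of Calder\'on's
uniqueness theorem for the static system, and we are not aware of a unique
continuation theorem that is valid for all smooth stiffness tensors.

The first step of the proof draws on the work of Lassas and Oksanen \cite{LO} on disjoint
source and receiver sets, see also \cite{Yl}. They extract from the data only
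relations between domains of influence. The rest of their argument is geometric:
it studies points where such domains touch, and it avoids bad directions by
tilting them slightly. We use similar relations for the support of a kernel that carries
the waves of one medium to those of the other. With three speeds the relations
locate this support only up to a cone, and the main task is to collapse the cone.
We show that its boundary would have to obey Snell's law of mode conversion in
all directions at once, and that this is impossible.

\subsection{Previous results}

The boundary control method is due to Belishev \cite{Be}, and to Belishev and
Kurylev \cite{BK} on manifolds. For smooth coefficients it depends on Tataru's
theorem \cite{Ta}. It extends to systems with one speed, such as Maxwell's
equations with scalar impedance \cite{KLS}. Unique continuation and
controllability for isotropic elasticity are treated in \cite{EINT,BL}.
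In the isotropic case, microlocal methods recover the wave speeds and the density
under conditions on the rays \cite{Ra,SUV,Bh}.

The closest anisotropic results are the following. C\^arstea, Nakamura and
Oksanen \cite{CNO} treat general stiffness tensors that are piecewise constant.
De Hoop, Nakamura and Zhai \cite{HNZ} treat piecewise analytic media with
transversely isotropic or orthorhombic symmetry. For smooth transversely
isotropic media, some of the parameters are recovered under geometric conditions
by Mazzucato and Rachele \cite{MR} and by de Hoop, Uhlmann and Vasy \cite{HUV}.
De Hoop, Ilmavirta, Lassas and V\'arilly-Alvarado \cite{HILV} use the algebraic
geometry of generic slowness surfaces to recover a tensor from a piece of its
slowness surface.

Kernels that intertwine two operators go back to Gel'fand and Levitan \cite{GL}.
We do not claim as new the general plan of confining such a kernel to shrinking
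neighbourhoods of the diagonal and comparing coefficients through its moments.
As far as we understand it, the recent preprint \cite{OA} on the smooth
anisotropic Calder\'on problem follows such a plan by elliptic methods.
No result of \cite{OA} is used here.

\section{Outline of the proof and notation}

Section \ref{sec:uc} shows that, after a blow-up at a regular point, the
supporting planes of a wave can move only with one of the three speeds.
Section \ref{sec:local} contains the local argument, which has four steps.
First, the data give a bounded operator $U$ that intertwines the two media.
Next to the region where $U$ is the identity, its kernel is supported in a cone
around the diagonal. Second, this cone has zero aperture. Third, the distance
of the support from the diagonal is bounded by the difference of the
coefficients. Fourth, that difference is bounded by a power of the distance with
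exponent greater than one. Hence both vanish. In Section \ref{sec:global} we
sweep the set $E$.

We write \eqref{wave} as $\p_t^2u+Lu=\rho^{-1}f$. The operator $L$ is elliptic,
and it is nonnegative and self-adjoint in $L^2(\R^3,\rho\,dx;\R^3)$.
The \emph{speeds} $v_1(\xi)\ge v_2(\xi)\ge v_3(\xi)$ are the square roots of the
eigenvalues of $a(\xi)$. We write $v_k(a,\xi)$ when $a$ varies. A real covector
$(\tau,\xi)$ is characteristic if $\tau=\pm v_k(\xi)$ for some $k$. The function
$v_1$ is a maximum of norms, so it is convex.

An \emph{acoustic axis} is a line through $0\in\R^3$ on which two speeds
coincide. It gives a singular point of the slowness surface, so a regular tensor
has finitely many acoustic axes. Off them the speeds are analytic. They tend to
infinity along every line, and therefore $\p_{\xi_3}v_k\ne0$ almost everywhere.

Let $V$ bound all speeds of the media at unit covectors. The flux of energy in
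the direction $\xi$ is at most $v_1(\xi)$ times the energy density, by the
Cauchy--Schwarz inequality. Hence, if $f$ is supported in $|x-y|\le r$, then
$\cos(t\sqrt L)f$ is supported in the ball $A=\{|x-y|\le r+V|t|\}$ and in each
half-space
\begin{equation}\label{speed}
\xi\cdot(x-y)\le r|\xi|+|t|\max_{x'\in A}v_1(a(x'),\xi).
\end{equation}

The \emph{upper limit} of a sequence of sets consists of the subsequential
limits of sequences of their points. We use the standard facts on dimension,
cell decomposition and piecewise smooth selection for semialgebraic sets
\cite{BCR}. Finally, $s_+=\max(s,0)$.

\section{Unique continuation and the speeds of plane fronts}\label{sec:uc}

\subsection{Regular tensors}

\begin{lemma}\label{generic}
All stiffness tensors outside a proper algebraic set are regular.
\end{lemma}

\begin{proof}
Take $\rho=1$, allow $c$ to be complex and drop positivity. Strengthen (R2) by
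allowing complex hyperplanes. By elimination theory, each of (R1) and (R2) then
fails on a Zariski closed set. It suffices to satisfy each of them once.

For $\xi\ne0$ the linear map $c\mapsto a(\xi)$ is onto the symmetric matrices.
This is clear for $\xi=e_1$ and follows in general by a linear change of
variables. By Sard's theorem, for almost every $c$ the map
$(\tau,\xi)\mapsto a(\xi)-\tau^2I$, $\xi\ne0$, is transversal to the manifolds of
symmetric matrices of fixed rank. The singular points of $P=0$ are then the
points of corank at least two. They form a cone of codimension at least three in
$\C^4$, which gives (R1).

For (R2) take an orthorhombic tensor with $c_{iijj}=-c_{ijij}$ for $i\ne j$.
Then $a(\xi)$ is diagonal with entries $q_i=\sum_jA_{ij}\xi_j^2$, where
$A_{ij}=c_{ijij}$ is an arbitrary symmetric matrix. Choose its six entries to be
distinct primes. Each quadric $q_i=\tau^2$ is smooth, so its plane sections are
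reduced. For $i\ne k$ the three ratios $A_{ij}/A_{kj}$ differ from each other and
from $1$. Hence two of the quadrics meet in a smooth irreducible quartic curve
that lies in no plane, and their plane sections have no common component.
\end{proof}

We call a real covector $n=(\tau,\xi)$ \emph{critical} if there is
$\theta\in\R^3$ such that
\begin{equation}\label{crit}
P(\zeta)=0,\qquad P'(\zeta)\cdot n=0,\qquad\text{where }\zeta=n+i(0,\theta).
\end{equation}
Since $P(0,\theta)>0$ for $\theta\ne0$, this forces $|\theta|\le C|n|$.
Being critical is therefore a closed condition on the pair $(a,n)$.
By Euler's identity, \eqref{crit} with $\theta=0$ says that $n$ is
characteristic. If $\theta\ne0$, then $n$ and $(0,\theta)$ span a real projective
line that meets the slowness surface with multiplicity at least two at a
non-real point. We call such real lines \emph{special}. In particular, for
$\nu\ne0$ the covector $(0,\nu)$ is critical exactly when $\nu$ is not simple.

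Let $\E\subset\R^4$ consist of the critical covectors with $\tau=0$ and of the
real multiples of $(1,\re k)$, where $(1,k)$ is a point of the slowness surface
of one of the following kinds:
\begin{itemize}
\item[(a)] a singular point,
\item[(b)] a non-real smooth point whose tangent plane is real,
\item[(c)] a real point with $P(1,k+se)=O(s^4)$ for some real unit vector $e$.
\end{itemize}

\begin{lemma}\label{dimension}
Let $c$ be regular. Then the non-simple covectors lie in finitely many planes,
the critical covectors form a semialgebraic set of dimension at most three,
and $\dim\E\le2$.
\end{lemma}

\begin{proof}
The surface contains no real line, because it has no real point with $\tau=0$.
A real plane cuts it in a reduced curve. A special line in this plane either
joins a non-real singular point of the curve to its conjugate, or is tangent to
the curve at two distinct smooth points. By the biduality theorem for plane
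curves, there are finitely many such lines. The plane $\tau=0$ gives the first
claim.

Real planes form a three-dimensional family, and each line lies in a
one-dimensional family of them. So the special lines form a set of dimension at
most two. Each of them meets the surface in finitely many points $(1,k)$.
A non-characteristic critical covector with $\tau\ne0$ is a multiple of one of
the resulting $(1,\re k)$. This gives the second claim.

It remains to show that the points (b) and (c) form sets of dimension at most
one. On a smooth cell of points $\zeta=(1,k)$ of kind (b), let $N\in\R^4$ be a
unit vector proportional to $P'(\zeta)$. From $N\cdot\zeta=N\cdot d\zeta=0$ we
get $dN\cdot\zeta=0$. Thus $dN$ is orthogonal to the three independent vectors
$\re\zeta$, $\im\zeta$ and $N$, and has rank at most one. The fibres of $N$
consist of singular points of a plane section, so they are finite by (R2).

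Suppose that the points (c) fill an open smooth piece of the real surface
$p(k):=P(1,k)=0$. After shrinking the piece we may choose $e$ smoothly.
Differentiate $p'e=0$ and $p''(e,e)=0$ along $e$, and use $p'''(e,e,e)=0$.
This gives $p'\dot e=0$ and $p''(e,\dot e)=0$. Where the Gaussian curvature is
nonzero, $\dot e$ is therefore parallel to the unit vector $e$, so it vanishes
and the integral curves of $e$ are straight. If the curvature vanishes
identically, the piece is developable. In both cases the surface contains a
segment and hence a real line, which is a contradiction.
\end{proof}

\begin{lemma}\label{commutant}
Let $c$ be regular and let $b(\xi)$ be a $3\times3$ matrix that is linear in
$\xi$ and commutes with $a(\xi)$ for all $\xi$. Then $b(\xi)=(v\cdot\xi)I$ for
some vector $v$.
\end{lemma}

\begin{proof}
At a smooth point of the cone $P=0$ in $\C^4$ the kernel of $a(\xi)-\tau^2I$ is a
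line, on which $b(\xi)$ acts as a scalar $\beta(\tau,\xi)$. The function $\beta$
is holomorphic, homogeneous of degree one and even in $\tau$. By (R1) the cone is
a hypersurface that is smooth in codimension one, so it is normal. Hence near the
origin $\beta$ is the restriction of a holomorphic function on $\C^4$. By
homogeneity and evenness this function can be taken to be $v\cdot\xi$. For real
$\xi$ off the acoustic axes, $b(\xi)$ then acts as $v\cdot\xi$ on a basis of
eigenvectors of $a(\xi)$.
\end{proof}

\subsection{Supports of waves}

We now let $a$ depend on $x$ and write $z=(t,x)$. A smooth real function $\phi$
is \emph{pseudoconvex} at $z$ if $n=d\phi(z)\ne0$ and
\begin{equation}\label{pc}
\phi''(\p_\zeta P,\overline{\p_\zeta P})
+\re(\p_zP\cdot\overline{\p_\zeta P})>0
\end{equation}
at all $\zeta$ that satisfy \eqref{crit}. This is H\"ormander's strong
pseudoconvexity of the level surface, restricted to zero time frequency.
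It is an open condition on the $1$-jet of $a$ and the $2$-jet of $\phi$,
and it holds automatically if $n$ is not critical.

A closed set $W\subset\R^4$ is \emph{admissible} for $a$ if no function $\phi|_W$
has a local maximum at a point where $\phi$ is pseudoconvex. This notion is
invariant under the changes of variables $(t,x)\mapsto r^{-1}(t,\pm(x-x_0))$,
with $a$ transformed accordingly.

\begin{lemma}[Tataru]\label{tataru}
The support of a smooth solution of $\p_t^2u+Lu=0$ is admissible.
The statement is local.
\end{lemma}

\begin{proof}
We reduce to scalar results, in the manner of \cite{EINT}. Let $\phi$ be
pseudoconvex at $z_0$. The scalar operator $P(x,D)$ has order six, is independent
of $t$ and is elliptic on $\tau=0$. By \cite{Ta,Ho}, see also
\cite[Th.~2.2]{LL}, there are $\e,\kappa>0$ and a quadratic polynomial $\varphi$
with the following properties. We have $\varphi(z_0)=0$, and
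$\varphi\le-\kappa|z-z_0|^2$ near $z_0$ wherever $\phi\le\phi(z_0)$. With
$G=e^{-\e D_t^2/2\lambda}e^{\lambda\varphi}$ and
$\|v\|_{5,\lambda}=\|(\lambda^2+|D|^2)^{5/2}v\|$,
\[
\lambda\|Gv\|_{5,\lambda}^2\le C\|GPv\|^2
+Ce^{-\kappa\lambda}\big(\|e^{\lambda\varphi}Pv\|^2
+\|e^{\lambda\varphi}v\|_{5,\lambda}^2\big)
\]
for large $\lambda$ and smooth $v$ supported near $z_0$. It is also shown in
\cite{Ta,Ho} that a compactly supported $v$ with $\|Gv\|=O(e^{-\kappa'\lambda})$
vanishes where $\varphi>-\kappa'$.

Suppose that $\phi\le\phi(z_0)$ on $\supp u$ near $z_0$. Applying the cofactor
matrix of the principal symbol to the system gives $P(x,D)u=Ru$, where $R$ is a
matrix operator of order five with coefficients independent of $t$. Apply the
estimate to the components of $v=\chi u$, where the cutoff $\chi$ equals one
near $z_0$. The terms with derivatives of $\chi$ are exponentially small, and so
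are the last two terms. The operator $G$ commutes with functions of $x$, and
\[
GD_j=(D_j+i\lambda\p_j\varphi-\e(\p_t\p_j\varphi)D_t)G.
\]
Hence $\|GRv\|\le C\|Gv\|_{5,\lambda}$, up to an exponentially small contribution
of the Gaussian tail in $t$. This term is absorbed for large $\lambda$.
Thus $\|Gv\|$ is exponentially small and $z_0\notin\supp u$.
\end{proof}

\begin{lemma}\label{limit}
Let $W_j$ be admissible for $a^j$, and let $a^j\to a$ in $C^1_{\rm loc}$.
Then the upper limit $W$ of the sets $W_j$ is admissible for $a$.
\end{lemma}

\begin{proof}
Let $\phi|_W$ have a local maximum at $z_0$. Subtracting $|z-z_0|^4$ makes it
strict. Along a subsequence, the new function has local maxima on $W_j$ at points
that tend to $z_0$. Pseudoconvexity fails at these points, and hence at $z_0$.
\end{proof}

Note also that a closed set is admissible if it is a union of admissible sets.
In the rest of this section $a_0$ is the constant Christoffel matrix of a regular
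tensor, and $v_k$ and $\E$ refer to $a_0$. The next lemma says that convexity in
three of the four variables removes the non-characteristic critical covectors
outside $\E$.

\begin{lemma}\label{round}
Let $a^j\to a_0$ in $C^1_{\rm loc}$, let $(z_j)$ be bounded, and suppose that
$\phi_j$ is not pseudoconvex for $a^j$ at $z_j$. Suppose that
$n_j=d\phi_j(z_j)\to n\notin\E$ and that $\phi_j''(z_j)$ tends to a positive
semidefinite matrix $H$ of rank three. Then $n_j$ is characteristic for $a^j$
at $z_j$ when $j$ is large.
\end{lemma}

\begin{proof}
Otherwise, along a subsequence, \eqref{crit} holds with $\theta_j\ne0$ and
\eqref{pc} fails. We may assume that $\theta_j\to\theta$. Then $n$ is critical,
and its time component is nonzero because $n\notin\E$.

If $\theta\ne0$, then $H(P'(\zeta),\overline{P'(\zeta)})\le0$ at the limit point
$\zeta$. So $P'(\zeta)$ is a complex multiple of a real vector spanning $\ker H$,
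and $\zeta$ is of kind (a) or (b). If $\theta=0$, consider the real polynomials
$s\mapsto P_j(n_j+s(0,\theta_j)/|\theta_j|)$, where $P_j$ is formed from $a^j$ at
$z_j$. They have double roots at $\pm i|\theta_j|$, so a limit of them vanishes
to order four at zero. Then $\zeta$ is of kind (c). Both cases contradict
$n\notin\E$.
\end{proof}

\subsection{Plane fronts}

A slight tilt of a supporting plane produces the convexity that
Lemma \ref{round} requires.

\begin{lemma}\label{tilt}
Let $X$ be a closed set of points $(p,w,\beta)\in\R^N\times\R^3\times\R$ on which
$(w,\beta)$ is bounded for bounded $p$. Suppose that
\[
m(p,\xi)=\max\{\xi\cdot w-\beta;\ (p,w,\beta)\in X\}
\]
is finite and affine in $p$ in a neighbourhood of $(p_0,\xi_0)$. Then for almost
every $\xi$ near $\xi_0$ the gradient $w_*(p)=\nabla_\xi m(p,\xi)$ exists and is
affine near $p_0$, and there is $\kappa>0$ such that
\begin{equation}\label{ball}
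\xi\cdot w-\beta-m(p,\xi)+2\kappa|w-w_*(p)|^2\le0
\quad\text{on $X$, for $p$ near $p_0$.}
\end{equation}
Equality holds at a point of $X$ of the form $(p_0,w_*(p_0),\beta_0)$.
\end{lemma}

\begin{proof}
Take a small simplex with $p_0$ in its interior. At each vertex $p$ the function
$m(p,\cdot)$ is convex, so by Alexandrov's theorem it is twice differentiable
almost everywhere. Taking convex combinations, we obtain for almost every $\xi$
near $\xi_0$
\[
(\xi+\theta)\cdot w-\beta\le m(p,\xi+\theta)
\le m(p,\xi)+\theta\cdot w_*(p)+C|\theta|^2,
\]
for $(p,w,\beta)\in X$ with $p$ in the simplex and for small $\theta$.
The choice $\theta=4\kappa(w-w_*(p))$ with small $\kappa$ gives \eqref{ball}.
By \eqref{ball}, a point that realizes $m(p_0,\xi)$ has $w=w_*(p_0)$.
\end{proof}

We will use the following observation several times.
\begin{itemize}
\item[(A)] Let $m(t,\xi)$ be continuous, and convex in $t$. Suppose that for
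$\xi$ near $\xi_0$ it is piecewise linear in $t$, with slopes among finitely many
continuous functions of $\xi$ that are distinct at $\xi_0$. If $m(\cdot,\xi_0)$
is affine near $t_0$, then $m$ is affine in $t$ near $(t_0,\xi_0)$.
\end{itemize}
Indeed, by convexity the slopes at nearby points are close to the slope at
$(t_0,\xi_0)$.

\begin{proposition}\label{fronts}
Let $W\subset\{(t,w);\ |w|\le C(1+|t|)\}$ be nonempty and admissible for $a_0$.
Then for each $\xi$ the function
\[
m(t,\xi)=\max\{\xi\cdot w;\ (t,w)\in W\}
\]
is finite, convex and piecewise linear in $t\in\R$, with slopes among the
numbers $\pm v_k(\xi)$.
\end{proposition}

\begin{proof}
By Lemma \ref{dimension}, over a dense open set of $\xi$ the critical set is
locally a finite union of disjoint continuous graphs. Fix $\xi_0$ in this set.
The function $m=m(\cdot,\xi_0)$ is upper semicontinuous with values in
$[-\infty,\infty)$. If $\chi$ is smooth and $m-\chi$ has a finite local maximum at
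$t$, then $(-\chi'(t),\xi_0)$ is critical. Hence, for all but finitely many
$\sigma$,
\[
m(t)-\sigma t\le\max_{i=1,2}\,(m(t_i)-\sigma t_i),\qquad t_1<t<t_2.
\]
Letting $\sigma\to\pm\infty$ shows that $m$ is finite everywhere. Letting
$\sigma$ tend to the slope of the chord shows that $m$ is convex. At almost every
$t$ it is then touched from above by a parabola, so $(-m'(t),\xi_0)$ is critical.
Thus $m$ is piecewise linear.

Let $t_0$ be interior to a linear piece. By (A), $m(t,\xi)$ is affine in $t$ near
$(t_0,\xi_0)$, with a continuous slope $\sigma(\xi)$. Apply Lemma \ref{tilt} with
$p=t$ and $\beta=0$, choosing $\xi$ outside the projection of $\E$, which is a
null set. The left side of \eqref{ball} has a local maximum on $W$, with
differential $(-\sigma(\xi),\xi)$ and a positive semidefinite Hessian of rank
three. By Lemma \ref{round} for a constant sequence, this differential is
characteristic. Letting $\xi\to\xi_0$ proves the claim for $\xi_0$. It extends to
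all $\xi$, because $m$ is continuous in $\xi$ and derivatives of convergent convex
functions converge almost everywhere.
\end{proof}

\section{Local determination of the medium}\label{sec:local}

From now on $\Lambda_{\rho_1,c_1,\omega}=\Lambda_{\rho_2,c_2,\omega}$.
The operators and Christoffel matrices of the two media are denoted by
$L_1,L_2$ and $a_1,a_2$.

\subsection{From the data to relations between domains of influence}

The matrix $\rho a(\xi)$ determines $c$. Indeed, the difference of two tensors
with the same matrix is antisymmetric in $(j,l)$ and symmetric in $(i,j)$, hence
zero. Take $u\in C_0^\infty((0,\infty)\times\omega)$ and define $f$ by
\eqref{wave} for the first medium. Equality of the data shows that $u$ solves
\eqref{wave} for the second medium too. Thus the media agree on $\omega$.

By Duhamel's formula the data determine $(\cos(t\sqrt L)f,g)$ for
$f,g\in L^2(\omega)$. The product formula for cosines, which is the
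Blagove\v{s}\v{c}enski\u{\i} identity in this setting, shows that
\[
U:\cos(t\sqrt{L_1})f\mapsto\cos(t\sqrt{L_2})f,\qquad f\in L^2(\omega),\ t\in\R,
\]
extends to an isometry between the closed spans of these vectors. We set $U=0$ on
the orthogonal complement. The spans and their complements are invariant under
the cosines, so
\[
F(t):=\cos(t\sqrt{L_2})U=U\cos(t\sqrt{L_1}).
\]
In particular $L_2U=UL_1$ on the domain of $L_1$. By elliptic regularity,
$U$ maps $C_0^\infty$ continuously to $C^\infty$. The adjoint $U^*$ has the same
properties with the media interchanged.

Let $\Omega$ be the largest open set on which $Uf=f$ and $U^*f=f$ for all
$f\in L^2$. Both operators fix $L^2(\omega)$, and taking adjoints gives
$\omega\subset\Omega$. For $f,g\in C_0^\infty(\Omega)$, the identities
$(Uf,g)_{\rho_2}=(f,U^*g)_{\rho_1}$ and $L_2Uf=UL_1f$ show that
\begin{equation}\label{agree}
\rho_1=\rho_2\quad\text{and}\quad c_1=c_2\quad\text{on }\overline\Omega.
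\end{equation}
This section proves the following local result.

\begin{proposition}\label{local}
Let $B\subset\Omega$ be an open ball and let $x_0\in\p B$. If $c_1(x_0)$ is regular
and the normal of $\p B$ at $x_0$ is simple for it, then $x_0\in\Omega$.
\end{proposition}

After a rigid motion, $x_0=0$ and the exterior normal there is $e_3$. Let $d$ be
the signed distance to $\p B$, negative in $B$. We put $a_0=a_1(0)=a_2(0)$,
and $v_k$ and $\E$ refer to $a_0$.

Let $S\subset\R_t\times\R^3_x\times\R^3_y$ be the support of the Schwartz kernel
of $F$, and let $Z\subset\R^3_x\times\R^3_y$ be that of $U$. Here $y$ is the input
variable. The set $S$ is even in $t$ and contains $\{0\}\times Z$. Its sections
\[
S_y=\{(t,x);\ (t,x,y)\in S\},\qquad S^x=\{(t,y);\ (t,x,y)\in S\}
\]
are the domains of influence, in one medium, of a point of the other. Since
products of test functions span a dense subspace, $S_y$ is the union of the upper
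limits of the supports of $F(\cdot)f_j$, over all sequences of test functions
$f_j$ whose supports shrink to $y$. The same holds for $S^x$ and $F^*$.
Lemmas \ref{tataru} and \ref{limit} and the finite speed of propagation now give:
\begin{itemize}
\item[(S1)] $S_y$ is admissible for $a_2$, and $S^x$ is admissible for $a_1$.
\item[(S2)] If $(t,x,y)\in S$, there are $(x',y),(x,y')\in Z$ with
$|x-x'|,|y-y'|\le V|t|$.
\item[(S3)] If $(t,x,y)\in S$ and $x\in\Omega$, then $|x-y|\le V|t|$, and
\eqref{speed} holds with $a=a_1$ and $r=0$.
\end{itemize}
For (S3) we used that $F(t)f=\cos(t\sqrt{L_1})f$ on $\Omega$.

\begin{lemma}\label{cone}
If $(x,y)\in Z$ and $x$ is close to $0$, then $|x-y|\le Cd(x)_+$.
If $(x,y)\in Z$ and $y$ is close to $0$, then $|x-y|\le Cd(y)_+$.
\end{lemma}

\begin{proof}
By symmetry it is enough to prove the first claim. Let $x\ne y$, and put
$r=\min(|x-y|,r_0)$ and $\gamma=(2+2V)^{-1}$. Let $A$ be the closed ball in
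$\R^4$ with centre $(0,x)$ and radius $\gamma r$. By (S3), $d(x')\ge0$ for all
$(t,x')\in S_y\cap A$. Hence
\[
\phi(t,x')=-d(x')-\kappa r^{-1}(t^2+|x'-x|^2)
\]
is at most $-\kappa\gamma^2r$ on $S_y\cap\p A$. If $\kappa$, $r_0$ and $|x|$ are
small, then $d\phi$ is so close to $(0,-e_3)$ that it is nowhere critical in $A$.
By (S1), the maximum of $\phi$ on $S_y\cap A$ is attained on $\p A$. Thus
$d(x)=-\phi(0,x)\ge\kappa\gamma^2r$. For $x$ close to $0$ this also forces
$r=|x-y|$.
\end{proof}

\subsection{From the relations to tangency with the diagonal}

\begin{proposition}\label{tangent}
For $(x,y)\in Z$ with $d(y)>0$ we have $|x-y|=o(d(y))$ as $y\to0$.
\end{proposition}

\begin{proof}
Let $\W$ be the set of all limits
\[
(t,w,s)=\lim r_j^{-1}(t_j,\,x_j-y_j,\,d(y_j)),
\qquad (t_j,x_j,y_j)\in S,\quad y_j\to0,\quad r_j\to0^+.
\]
It is a closed cone, even in $t$. In such a limit $d(x_j)/r_j\to s+w_3$.
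Lemma \ref{cone}, (S2) and (S3) give, on $\W$,
\begin{align}
|w|&\le C\min(s_+,(s+w_3)_+)+V|t|,\label{W1}\\
\xi\cdot w&\le v_1(\xi)|t|\quad\text{for all $\xi$, if }s+w_3<0.\label{W2}
\end{align}
In the coordinates $(t,w)$, each section $s=\text{const}$ of $\W$ is a union of
upper limits of rescaled sets $S_{y_j}$. Each section $s+w_3=\text{const}$ is a
union of upper limits of rescaled sets $S^{x_j}$. So sections of both kinds are
admissible for $a_0$.

Let $K=\{w;\ (0,w,1)\in\W\}$. By Lemma \ref{cone} it suffices to show that
$K\subset\{0\}$, and we may assume that $K$ is nonempty. For $s>0$ put
\[
m(t,s,\xi)=\max\{\xi\cdot w;\ (t,w,s)\in\W\}=s\,m(t/s,1,\xi).
\]
By Proposition \ref{fronts} and evenness, the function $m(t,1,\xi)$, $t\ge0$,
consists of linear pieces $v_k(\xi)t+h_k(\xi)$. Not every $k$ need occur.
The intercept of the first piece is the support function
$h(\xi)=\max_{w\in K}\xi\cdot w$.

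\emph{Step 1: Snell's law.} Suppose that $\xi$ is off the acoustic axes and that
the piece $k$ occurs. We claim that
\begin{equation}\label{snell}
v_k(\xi)=v_l(\xi+h_k(\xi)e_3)\quad\text{for some }l.
\end{equation}
By (A), $m=v_kt+h_ks$ near $(t_0,1,\xi)$ for some $t_0>0$. In particular $h_k$ is
defined and continuous near $\xi$, and it is enough to prove \eqref{snell} at
almost every nearby covector. We may therefore assume that Lemma \ref{tilt}
applies at $\xi$, with $p=(t,s)$ and $\beta=0$, and that
$\p_{\xi_3}v_k(\xi)\ne0$. The map $\xi\mapsto(-v_k(\xi),\xi_1,\xi_2)$ is a local
diffeomorphism at such points, and $\dim\E\le2$. So we may also assume that the
line $(-v_k(\xi),\xi+\R e_3)$ misses $\E$.

Restrict the left side of \eqref{ball} to the section $s+w_3=\text{const}$ through
the point of equality. At that point it has a local maximum on the section, with
differential $(-v_k,\xi+h_ke_3)$. Its quadratic part is
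\[
2\kappa\,|w+w_3\nabla h_k-t\nabla v_k|^2 .
\]
This has rank three, because the range of the linear map inside contains $e_1$,
$e_2$ and $\nabla v_k$. By Lemma \ref{round} the differential is characteristic,
which is \eqref{snell}.

Now fix a line $\xi=(\xi_1,\xi_2,r)$, $r\in\R$, that meets neither the origin nor
an acoustic axis, and regard all functions of $\xi$ as functions of $r$. On this
line $v_1>v_2>v_3$. Each $v_k$ is analytic and semialgebraic and tends to
$+\infty$ at both ends, so it has finitely many critical points. The convex
function $v_1$ has a unique minimum point $r_*$.

\emph{Step 2: if the piece $k=1$ occurs, then $h_1\le0$.} The largest slope
$\lim_{t\to\infty}m(t,1,\xi)/t$ is Lipschitz in $\xi$ by \eqref{W1}. If it equals
$v_1$ at one point of the line, it does so in a neighbourhood of the whole line.
Then $h_1$ is continuous on $\R$, and the index $l$ in \eqref{snell} for $k=1$ is
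constant.

Let $r<r_*$ and let $w(t)$ realize $m(t,1,\xi)$. It is a subgradient of
$m(t,1,\cdot)$ at $\xi$, so $w(t)/t\to\nabla v_1(\xi)$. As $v_1'(r)<0$, we have
$1+w_3(t)<0$ for large $t$, and \eqref{W2} gives $h_1(r)\le0$. If $l\ne1$, then
$h_1$ has no zeros by \eqref{snell}, so it is negative everywhere. If $l=1$, then
\eqref{snell} excludes $h_1(r)>0$ for $r\ge r_*$, since $v_1$ is strictly
increasing there.

\emph{Step 3: $h\le0$ on the line.} By \eqref{W1}, $1+w_3$ has a positive lower
bound on $K$. Hence $\eta(r)=r+h(r)$ is an increasing homeomorphism of $\R$.
Wherever $h(r)>0$, Steps 1 and 2 give
\begin{equation}\label{slow}
v_k(r)=v_l(\eta(r))\quad\text{for some $k\in\{2,3\}$ and some $l$.}
\end{equation}
Suppose that $h>0$ on a maximal nonempty open interval. If the interval has a
finite endpoint $\alpha$, then $\eta(\alpha)=\alpha$. For $r$ in the interval
close to $\alpha$, the distinct points $r$ and $\eta(r)$ are close to $\alpha$ and
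on the same side of it. Then \eqref{slow} forces $k=l$, although $v_k$ is strictly
monotone there. So $h>0$ on all of $\R$.

For large $r$ all speeds increase, so $l>k$ in \eqref{slow}, that is,
$v_2(r)=v_3(\eta(r))$. The set where this equation holds is closed. At any of its
points
\[
v_3(r)<v_2(r)=v_3(\eta(r))<v_2(\eta(r))<v_1(\eta(r)),
\]
so no other case of \eqref{slow} is possible nearby. Hence the set is also open,
and it is all of $\R$. But for very negative $r$ we have $r<\eta(r)$ with both
points in the range where $v_3$ decreases, so that $v_3(\eta(r))<v_3(r)<v_2(r)$.
This is a contradiction.

The lines considered are dense, so $h\le0$ on $\R^3$ and $K=\{0\}$.
\end{proof}

\subsection{From the coefficients to the support of the kernel}

Let $q(y)=d(y)+|y|^2$. The lens $D_\lambda=\{d\ge0,\ q\le\lambda\}$ is compact and
lies in $|y|^2\le\lambda$. Define the nondecreasing functions
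\[
\delta(\lambda)=\sup\{|x-y|;\ (x,y)\in Z,\ q(y)\le\lambda\},\qquad
\mu(\lambda)=\sup_{q(y)\le\lambda}|a_1(y)-a_2(y)|.
\]
Points $y\in B$ contribute to neither. Proposition \ref{tangent},
Lemma \ref{cone} and Taylor's formula give
\begin{equation}\label{start}
\delta(\lambda)=o(\lambda),\qquad \mu(\lambda)=O(\lambda^\infty),
\qquad\lambda\to0^+.
\end{equation}

\begin{lemma}\label{halve1}
There are $N,\lambda_0>0$ with the following property. If
$0<N\e\le\lambda\le\lambda_0$ and $\delta(\lambda),\mu(\lambda)\le\e$, then
$\delta(\lambda-N\e)\le\e/2$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $N_j\to\infty$, $\lambda_j\to0$ and $\e_j$.
On $[0,\lambda_j]$ let
\[
g_j(s)=\e_j\lambda_j^{-1/2}s
+2\e_j\exp\Big(\frac{s-\lambda_j}{\e_j\sqrt{N_j}}\Big).
\]
Then $g_j(\lambda_j-N_j\e_j)=o(\e_j)$ and $2\e_j\le g_j(\lambda_j)\le3\e_j$ for
large $j$. Moreover,
\begin{equation}\label{g}
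g_j'\ge\e_j\lambda_j^{-1/2},\qquad \sup\,(g_j'+\e_jg_j'')\to0.
\end{equation}
Let $X$ be the upper limit of the sets
\[
X_j=\{\e_j^{-1}(t',\,x-y,\,g_j(q(y)));\ (t',x,y)\in S,\ y\in D_{\lambda_j}\},
\]
whose points we denote by $(t,w,\beta)$. By (S2), $|w|\le1+V|t|$ on $X_j$.
By assumption, $X$ contains a point $(0,w,0)$ with $|w|\ge1/2$.

As before, each section $\beta=\text{const}$ of $X$ is admissible for $a_0$.
Apply Proposition \ref{fronts} to the nonempty sections and take the supremum over
$\beta$. We find that $m(t,\xi)=\max\{\xi\cdot w-\beta;\ (t,w,\beta)\in X\}$ is a
maximum of finitely many affine functions of $t$, with slopes among
$\pm v_k(\xi)$. Choose a unit covector $\xi_0$ off the acoustic axes, and a small
$t_0>0$ interior to a linear piece, such that
\[
m(t_0,\xi_0)>1/4>2Vt_0 .
\]
Let $\pm v_k(\xi_0)$ be the slope of that piece. By (A), Lemma \ref{tilt} applies
with $p=t$. We take $\xi$ in that lemma outside the projection of $\E$, with
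$|\xi|\le2$, $\p_{\xi_3}v_k(\xi)\ne0$ and $m(t_0,\xi)>1/4$. Put
\[
\Phi(t,w)=\xi\cdot w-m(t,\xi)+\kappa|w-w_*(t)|^2-(t-t_0)^4.
\]
Restrict $t$ to a short closed interval centred at $t_0$. The maximum of
$\Phi-\beta$ on $X$ is zero, and it is attained only where
$(t,w)=(t_0,w_*(t_0))$ and $\xi\cdot w-\beta=m(t_0,\xi)$. Along a subsequence,
maximum points of $\Phi-\beta$ on $X_j$ converge to such a point. Let
$(t_j',x_j,y_j)\in S$ be the corresponding points.

For large $j$, the point $y_j$ is interior to $D_{\lambda_j}$. Indeed, if
$d(y_j)=0$, then $|w|\le V|t|$ by (S2) and Lemma \ref{cone}. If
$q(y_j)=\lambda_j$, then $\beta\ge2$. In both cases
$\xi\cdot w-\beta\le2V|t|<1/4$, which is impossible. Therefore
\[
\Phi(t'/\e_j,(x-y)/\e_j)-g_j(q(y))/\e_j
\]
has a local maximum on $S$ at $(t_j',x_j,y_j)$.

Freeze first $y=y_j$ and then $x=x_j$, and use the coordinates $(t,w)$ in both
cases. Let $(\tau_j,\xi_j)$ be the differential of $\Phi$ at the maximum point.
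The differentials of the two restricted functions are $(\tau_j,\xi_j)$ and
$(\tau_j,\xi_j+g_j'\nabla q(y_j))$. By \eqref{g}, both tend to
$(\mp v_k(\xi),\xi)\notin\E$, and both Hessians tend to that of
$\kappa|w-w_*(t)|^2$. By (S1) and Lemma \ref{round}, the two differentials are
characteristic. The speeds are distinct at $\xi$, so for large $j$
\[
v_k(a_2(x_j),\xi_j)=|\tau_j|=v_k(a_1(y_j),\xi_j+g_j'\nabla q(y_j)).
\]
Here $|a_2(x_j)-a_1(y_j)|\le C|x_j-y_j|+\mu(\lambda_j)\le C\e_j$. The function
$v_k$ is smooth near $(a_0,\xi)$, $\nabla q(y_j)\to e_3$, and
$\p_{\xi_3}v_k(\xi)\ne0$. It follows that $g_j'(q(y_j))\le C\e_j$, contrary to
\eqref{g}.
\end{proof}

\subsection{From the support of the kernel to the coefficients}

Write $T=U^*$. By Lemma \ref{cone}, the values of $Tf$ near $0$ depend only on
the values of $f$ in a bounded set. So $T$ is a continuous map from
$C^\infty(\R^3)$ to smooth functions on a fixed neighbourhood of $0$, and
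$L_1T=TL_2$ there.

\begin{lemma}\label{halve2}
Let $\lambda$ and $\e>0$ be small, with $\delta(\lambda)\le\e$ and
$\e^{1/10}\le\lambda$. Then $\mu(\lambda-\e^{1/10})\le C\e^{8/5}$. Moreover,
$|Tf-f|\le C_f\e^{8/5}$ on $D_{\lambda-\e^{1/10}}$ for each smooth $f$.
The constants do not depend on $\lambda$ or $\e$.
\end{lemma}

\begin{proof}
Let $f(x)=Ax+e$, with $A$ antisymmetric, be an infinitesimal rigid motion. Then
$L_1f=L_2f=0$, so $Tf-f$ is a static solution for the first medium that vanishes
on $B$. Since $(0,e_3)$ is not critical at $0$, Lemma \ref{tataru} gives $Tf=f$
near $0$. The neighbourhood can be taken the same for all rigid motions, as they
form a finite-dimensional space.

In particular $T$ fixes constants. Hence we can write
\[
T=I+\B+R,\qquad \B=\sum_jb^j(y)\p_j,
\]
where the $b^j$ are smooth matrices and $R$ annihilates affine functions.
The operator $\B$ annihilates rigid motions.

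Suppose that the ball $B(y_0,\e)$ near $0$ lies in $\{q<\lambda\}$. On this ball
$Tf$ depends only on $f|_{B(y_0,3\e)}$. As $T$ is bounded in $L^2$,
\[
\|Tf\|_{L^2(B(y_0,\e))}\le C\e^{3/2}\sup_{B(y_0,3\e)}|f|.
\]
Apply this first to the affine functions that vanish at $y_0$, and then to $f$
minus its first order Taylor polynomial at $y_0$. The quadratic means of $b^j$ and
$Rf$ over $B(y_0,\e)$ are thus $O(\e)$ and $O(\e^2)$, respectively.

Let $y\in D_{\lambda-\e^{1/10}}$ and $\ell=\e^{1/10}/4$. Covering $B(y,\ell)$ by
such balls shows that the quadratic mean of $Rf$ over $B(y,\ell)$ is $O(\e^2)$.
Taylor's formula and the equivalence of norms on polynomials give
\[
|\p^\alpha g(y)|\le C\ell^{-|\alpha|}
\big(\ell^{-3/2}\|g\|_{L^2(B(y,\ell))}+\ell^{20}\|g\|_{C^{20}}\big),
\qquad|\alpha|\le4 .
\]
The function $g=Rf$ does not depend on $\e$. Hence
$\p^\alpha Rf(y)=O(\e^{8/5})$ for $|\alpha|\le4$.

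The intertwining identity reads
\[
Q:=L_1-L_2+L_1\B-\B L_2=RL_2-L_1R .
\]
Here $Q$ is a differential operator of order three. Applying it to polynomials of
degree at most three shows that its coefficients, and their derivatives up to
order two, are $O(\e^{8/5})$ at $y$. Up to a constant factor, the principal symbol
of $Q$ is $a_1(\xi)b(\xi)-b(\xi)a_2(\xi)$, where $b(\xi)=\sum_jb^j\xi_j$.

Consider the linear map $b\mapsto a_1(y)b-ba_2(y)$ on the finite-dimensional
space of those $b$ for which $\sum_jb^j\p_j$ annihilates rigid motions. It is
injective at $y=0$. Indeed, by Lemma \ref{commutant} an element of its kernel
corresponds to $v\cdot\nabla$, and then $Av=0$ for all antisymmetric $A$. So the
map has a smooth left inverse for $y$ near $0$. Therefore the $b^j$ and their
derivatives up to order two are $O(\e^{8/5})$ at $y$. The second order
coefficients of $Q$ now give the estimate for $a_1-a_2$, and $Tf-f=\B f+Rf$ gives
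the other estimate.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
Let $\lambda$ be small. By \eqref{start}, both $\delta(\lambda)$ and
$\mu(\lambda)$ are at most $\e_0=\lambda/(4N)$. Apply Lemma \ref{halve1}
repeatedly with $\e_i=2^{-i}\e_0$, for as long as $\e_i\ge\mu(\lambda)$. The level
drops by at most $N\sum_i\e_i=\lambda/2$ in total. Hence
$\delta(\lambda/2)\le\mu(\lambda)$, and so $\delta(\lambda)=O(\lambda^\infty)$.

Now fix a small $\lambda$ with $\delta(\lambda),\mu(\lambda)\le\lambda^{20}$, and
put
\[
\e_i=2^{-i}\lambda^{20},\qquad s_0=\lambda,\qquad s_{i+1}=s_i-\e_i^{1/10}.
\]
Then $s_i\ge\lambda-C\lambda^2\ge\lambda/2$. For small $\lambda$ we also have
$N\e_i\le\e_i^{1/10}$ and $C\e_i^{8/5}\le\e_i/2$. Lemmas \ref{halve1} and
\ref{halve2} give $\delta(s_i),\mu(s_i)\le\e_i$ by induction. Thus
$\delta(\lambda/2)=0$. Letting $\e\to0$ in Lemma \ref{halve2}, we see that
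$U^*f=f$ on $\{q<\lambda/2\}$ for all test functions $f$, and so for all
$f\in L^2$.

By \eqref{agree}, the hypotheses at $0$ are symmetric in the two media.
Interchanging them gives $Uf=f$ on a neighbourhood of $0$ that does not depend on
$f$. Hence $0\in\Omega$.
\end{proof}

\section{Global determination of the medium}\label{sec:global}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{agree} it suffices to show that $E\subset\Omega$. Otherwise $\psi$
attains its minimum over the compact set $E\setminus\Omega$ at a point $x_0$.
Since $\omega\subset\Omega$, the set $\{x\in O;\ \psi(x)<\psi(x_0)\}$ lies in
$\Omega$. It contains a ball whose boundary passes through $x_0$ with normal
$d\psi(x_0)$. Proposition \ref{local} gives $x_0\in\Omega$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The media have the same Taylor series on $\p M$, so they extend to media on $\R^3$
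that agree on $\omega=\R^3\setminus\overline M$. Let $u_1$ be the wave produced in
the first medium by a force in $\omega$. Replace it in $M$ by the wave of the
second medium with the same boundary displacement. The tractions match, so the
resulting function is a weak solution of \eqref{wave} for the second medium, with
the same force. By uniqueness,
$\Lambda_{\rho_1,c_1,\omega}=\Lambda_{\rho_2,c_2,\omega}$. Extend $\psi$ smoothly
and subtract a constant so that $\psi<0$ on $\overline M$. Then Theorem \ref{main}
applies with $E=\overline M$.

For the second statement, take $c_0$ outside the algebraic set of
Lemma \ref{generic}. By Lemma \ref{dimension} it has a simple covector $\nu$.
All tensors close to $c_0$, and their positive multiples, are regular and have
$\nu$ as a simple covector. We take $\psi(x)=\nu\cdot x$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Be} M.~I. Belishev. An approach to multidimensional inverse problems for
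the wave equation. \emph{Dokl. Akad. Nauk SSSR} 297 (1987).

\bibitem{BK} M.~I. Belishev and Y.~V. Kurylev. To the reconstruction of a
Riemannian manifold via its spectral data (BC-method). \emph{Comm. Partial
Differential Equations} 17 (1992).

\bibitem{BL} M.~I. Belishev and I.~Lasiecka. The dynamical Lam\'e system:
regularity of solutions, boundary controllability and boundary data continuation.
\emph{ESAIM Control Optim. Calc. Var.} 8 (2002).

\bibitem{Bh} S.~Bhattacharyya. Local uniqueness of the density from partial
boundary data for isotropic elastodynamics. \emph{Inverse Problems} 34 (2018).

\bibitem{BCR} J.~Bochnak, M.~Coste and M.-F. Roy. \emph{Real Algebraic Geometry}.
Springer, 1998.

\bibitem{CNO} C.~I. C\^arstea, G.~Nakamura and L.~Oksanen. Uniqueness for the
inverse boundary value problem of piecewise homogeneous anisotropic elasticity in
the time domain. \emph{Trans. Amer. Math. Soc.} 373 (2020).

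\bibitem{EINT} M.~Eller, V.~Isakov, G.~Nakamura and D.~Tataru. Uniqueness and
stability in the Cauchy problem for Maxwell and elasticity systems. In
\emph{Nonlinear Partial Differential Equations and their Applications}, Stud.
Math. Appl. 31, North-Holland, 2002.

\bibitem{GL} I.~M. Gel'fand and B.~M. Levitan. On the determination of a
differential equation from its spectral function. \emph{Izv. Akad. Nauk SSSR Ser.
Mat.} 15 (1951).

\bibitem{HILV} M.~V. de Hoop, J.~Ilmavirta, M.~Lassas and A.~V\'arilly-Alvarado.
Reconstruction of generic anisotropic stiffness tensors from partial data around
one polarization. Preprint, 2023.

\bibitem{HNZ} M.~V. de Hoop, G.~Nakamura and J.~Zhai. Unique recovery of piecewise
analytic density and stiffness tensor from the elastic-wave Dirichlet-to-Neumann
map. \emph{SIAM J. Appl. Math.} 79 (2019).

\bibitem{HUV} M.~V. de Hoop, G.~Uhlmann and A.~Vasy. Recovery of material
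parameters in transversely isotropic media. \emph{Arch. Ration. Mech. Anal.} 235
(2020).

\bibitem{Ho} L.~H\"ormander. On the uniqueness of the Cauchy problem under partial
analyticity assumptions. In \emph{Geometrical Optics and Related Topics},
Birkh\"auser, 1997.

\bibitem{KLS} Y.~Kurylev, M.~Lassas and E.~Somersalo. Maxwell's equations with a
polarization independent wave velocity: direct and inverse problems.
\emph{J. Math. Pures Appl.} 86 (2006).

\bibitem{LO} M.~Lassas and L.~Oksanen. Inverse problem for the Riemannian wave
equation with Dirichlet data and Neumann data on disjoint sets. \emph{Duke Math.
J.} 163 (2014). arXiv:1208.2105.

\bibitem{LL} C.~Laurent and M.~L\'eautaud. Quantitative unique continuation for
operators with partially analytic coefficients. Application to approximate control
for waves. \emph{J. Eur. Math. Soc.} 21 (2019).

\bibitem{MR} A.~L. Mazzucato and L.~V. Rachele. On uniqueness in the inverse
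problem for transversely isotropic elastic media with a disjoint wave mode.
\emph{Wave Motion} 44 (2007).

\bibitem{OA} OpenAI. Smooth anisotropic uniqueness in the Calder\'on problem from
one boundary patch. Preprint, 2026, \texttt{github.com/openai/math}.

\bibitem{Ra} L.~V. Rachele. An inverse problem in elastodynamics: uniqueness of
the wave speeds in the interior. \emph{J. Differential Equations} 162 (2000).

\bibitem{SUV} P.~Stefanov, G.~Uhlmann and A.~Vasy. Local recovery of the
compressional and shear speeds from the hyperbolic DN map. \emph{Inverse
Problems} 34 (2018).

\bibitem{Ta} D.~Tataru. Unique continuation for solutions to PDE's; between
H\"ormander's theorem and Holmgren's theorem. \emph{Comm. Partial Differential
Equations} 20 (1995).

\bibitem{Yl} L.~Ylinen. Uniqueness and nonuniqueness in the disjoint data inverse
problem: a sharp spectral threshold. arXiv:2610.00871.

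\end{thebibliography}
\end{document}
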